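\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Exa}[Thm]{Example}
\def\Om{\Omega}
\def\om{\omega}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\MM{\mathbf M}
\def\spt{\operatorname{spt}}
\def\dist{\operatorname{dist}}
\def\conv{\operatorname{conv}}
\def\tr{\operatorname{tr}}
\def\Div{\operatorname{div}}
\def\Hess{\operatorname{Hess}}
\def\res{\,\llcorner\,}
\def\cur#1{[\![#1]\!]}

\begin{document}
\title[Boundary regularity at $m$-convex barriers]{Boundary regularity of area minimizing currents at $m$-convex barriers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study an area minimizing $m$-current $T$, of arbitrary codimension, with smooth boundary $\Gamma$ in $\R^n$. When $\Gamma$ is connected, we show that $T$ is a smooth manifold with boundary near every point of $\Gamma$ on the relative boundary of the convex hull of $\Gamma$. This removes uniform convexity from the boundary regularity theorem of Allard \cite{A75}. Regularity also holds, in any Riemannian manifold, at a barrier whose $m$ smallest principal curvatures have nonnegative sum, away from the sheets of $T$ which lie inside the barrier. Both results come from a Hopf lemma for stationary varifolds with boundary. In particular, an area minimizing surface has finite topology if it spans a smooth Jordan curve lying on the relative boundary of its convex hull.

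\medskip\noindent
49Q15, 49Q05, 49Q20, 53A10
\end{abstract}
\maketitle

\section{Minimal varieties at an $m$-convex barrier and the regularity of minimizers}
\label{s1}

Let $M$ be a smooth Riemannian manifold, which we regard as a submanifold of $\R^n$, and let $\Om\subset M$ be a domain with smooth boundary $b\Om$. Let $2\le m<\dim M$, and let $\Gamma\subset\bar\Om$ be a smooth compact oriented $(m-1)$-manifold without boundary. We take an integral $m$-current $T$ with compact support in $\bar\Om$ and with $\partial T=Q\cur\Gamma$ for an integer $Q\ge1$. We assume that $T$ is \emph{minimizing in $\bar\Om$}, which means that
\begin{equation}
\label{1.1}
\MM(T)\le\MM(T+\partial R)
\end{equation}
for every integral $(m+1)$-current $R$ with compact support in $\bar\Om$. When $Q=1$, a point of $\Gamma$ is called \emph{regular} if, near it, $T$ is a smooth embedded manifold with boundary $\Gamma$ and multiplicity one.

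In codimension one the boundary behavior of $T$ is described by Hardt--Simon \cite{HS79}. In higher codimension, even a smooth Jordan curve in $\R^4$ can carry infinitely many singular points \cite{DDHM}, and for a suitable metric on $\R^4$ the minimizer can have infinite topology \cite{DDH}. The classical condition which rules this out is due to Allard \cite[\S5]{A75}: if $\Gamma$ lies on the boundary of a \emph{uniformly} convex set, all its points are regular. A barrier of this kind is also used for $Q>1$ in \cite{DNS}. Uniform convexity traps $T$ in a wedge of opening less than $\pi$. Convexity alone gives only a half-space, and a tangent cone of $T$ might then have sheets in the supporting hyperplane. As far as we know, regularity in this case has remained open in higher codimension.

We only ask that $b\Om$ be \emph{$m$-convex}: its principal curvatures $\kappa_1\le\kappa_2\le\dots$ with respect to the inner normal satisfy
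\begin{equation}
\label{1.2}
\kappa_1+\dots+\kappa_m\ge0.
\end{equation}
Equivalently, its second fundamental form has nonnegative trace on each tangent $m$-plane. We are going to see that the wedge is still there, with an opening which depends on $T$.

This is a property of varifolds. For an $m$-varifold $V$ with weight $\|V\|$ we write $\delta V(X)=\int\Div_PX\,dV(x,P)$. Following White \cite{W10}, we say that $V$ \emph{minimizes to first order off $\Gamma$} if $\spt\|V\|\subset\bar\Om$ and $\delta V(X)\ge0$ for every $C^1$ field $X$ tangent to $M$ which has compact support disjoint from $\Gamma$ and does not point out of $\Om$ along $b\Om$. By \eqref{1.1}, the varifold of $T$ has this property. We say that $V$ has \emph{bounded mean curvature off $\Gamma$} if, for a locally bounded $H$ and for all $\R^n$-valued $C^1$ fields $X$ with compact support disjoint from $\Gamma$,
\begin{equation}
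\label{1.3}
\delta V(X)=-\int H\cdot X\,d\|V\|.
\end{equation}
We use two results of \cite[\S\S3,4]{A75}. Let $V$ be integral and satisfy \eqref{1.3} near $x_o\in\Gamma$.
\begin{itemize}
\item[(A)] The density $\Theta(V,x_o)$ exists and is finite, and for small $s$
$$
\int_{B_s(x_o)}\frac{|P^\perp(x-x_o)|^2}{|x-x_o|^{m+2}}\,dV(x,P)<\infty.
$$
\item[(B)] If $\Theta(V,x_o)=\frac12$, then near $x_o$ the varifold $V$ is a $C^{1,\alpha}$ manifold with boundary $\Gamma$ and multiplicity one.
\end{itemize}
By (A), every sequence of blow-ups of $V$ at $x_o$ has a convergent subsequence; the limits are the \emph{tangent varifolds}. We put $\Sigma=T_{x_o}\Gamma$, and $H_\om=\Sigma+[0,\infty)\,\om$ for a unit vector $\om\perp\Sigma$.

\begin{Thm}
\label{t1.1}
Let $b\Om$ be $m$-convex, let $V$ be an integral $m$-varifold which minimizes to first order off $\Gamma$, and let $V_+$ be its restriction to the open set $\Om$.
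\begin{itemize}
\item[(i)] $V_+$ is stationary in $M\setminus\Gamma$, so it satisfies \eqref{1.3}, and
$$\spt\|V_+\|\cap b\Om\subset\Gamma.$$
\item[(ii)] For each $x_o\in\Gamma\cap b\Om$ there is $c>0$ such that
$$
\dist(x,b\Om)\ge c\,\dist(x,\Gamma)\quad\text{for $x\in\spt\|V_+\|$ near $x_o$.}
$$
\item[(iii)] Outside $\Sigma$, each tangent varifold of $V_+$ at such a point is a finite sum of half-planes $H_\om$, where the vectors $\om$ point strictly into $\Om$.
\end{itemize}
\end{Thm}

Section~\ref{s2} is devoted to the proof. Part (i) is a maximum principle of a familiar kind. It was proved by Jorge--Tomi \cite{JT03} for smooth minimal submanifolds, by Solomon--White \cite{SW89} in codimension one, and by White \cite{W10} when \eqref{1.2} is strict. Parts (ii) and (iii) are what we need at the boundary. To pass from them to regularity we follow \cite[\S5]{A75}; we give the details because $T$ is only required to minimize in $\bar\Om$. In the next statement $\Om=M$ is allowed.

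\begin{Pro}
\label{p1.2}
Let the varifold of $T$ satisfy \eqref{1.3} near $x_o\in\Gamma$. Assume that one of its tangent varifolds at $x_o$ is supported in the union of $\Sigma$ and finitely many half-planes $H_{\om_i}$, with $\om_i\ne-\om_k$ for all $i,k$. Then $T$ has density $\frac Q2$ at $x_o$. If $Q=1$, then $x_o$ is regular.
\end{Pro}

\begin{proof}
We first observe that if a minimizing current is a sum $T'+T''$ with $\|T'+T''\|=\|T'\|+\|T''\|$, then $T'$ is minimizing, by the triangle inequality for the mass.

Let $x_o=0$, and let $T_j$ and $\Om_j$ be the blow-ups of $T$ and $\Om$ which give the tangent varifold. By (A) and the Federer--Fleming theorem, we may assume that $T_j$ converges to a locally integral current $C$ with $\partial C=Q\cur\Sigma$. We claim that $\|T_j\|\to\|C\|$ and that $C$ is locally minimizing in $\R^n$. The argument is that of \cite[34.5]{S83}.

Fix $a>0$. By \cite[31.2]{S83}, $C-T_j=\partial R_j+S_j$ in $B_{2a}$, where $R_j$ and $S_j$ are integer rectifiable currents whose masses in $B_{2a}$ tend to $0$. After passing to a subsequence, we can choose $t\in(a,2a)$ so that none of these currents gives mass to $bB_t$ and the slices $Z_j=\partial(R_j\res B_t)-(\partial R_j)\res B_t$ satisfy $\MM(Z_j)\to0$. For an integral $(m+1)$-current $Y$ supported in $B_a$ we have
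\begin{equation}
\label{1.4}
T_j\res B_t+\partial(R_j\res B_t+Y)=(C-S_j)\res B_t+Z_j+\partial Y.
\end{equation}
The set $\bar\Om$ has positive reach near $0$. Hence, for large $j$, the nearest point projection onto $\bar\Om_j$ is defined on $B_{2a}$, and its Lipschitz constant there tends to $1$ (see \cite[4.8]{F59}). It fixes $T_j\res B_t$, which is minimizing in $\bar\Om_j$. Pushing \eqref{1.4} forward by this projection we find
$$
\limsup_j\|T_j\|(B_t)\le\|C+\partial Y\|(B_t).
$$
The case $Y=0$ and the lower semicontinuity of mass give $\|T_j\|\to\|C\|$ in $B_t$. The general case then shows that $C$ is minimizing. This proves the claim.

Thus $C$ is supported in the half-planes. Orient them so that $\partial\cur{H_{\om_i}}=\cur\Sigma$. The constancy theorem gives $C=\sum_i\theta_i\cur{H_{\om_i}}$, with integers $\theta_i$ whose sum is $Q$. Suppose that $\theta_i>0>\theta_k$. By the first observation, the cycle $\cur{H_{\om_i}}-\cur{H_{\om_k}}$ is locally minimizing. It is therefore stationary across $\Sigma$, which forces $\om_i+\om_k=0$, against the hypothesis. So all $\theta_i$ are nonnegative and the density is $\frac12\sum_i\theta_i=\frac Q2$. When $Q=1$ we apply (B), and then the Schauder estimates for the minimal surface system.
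\end{proof}

\begin{Thm}
\label{t1.3}
Let $b\Om$ be $m$-convex and put $T_0=T\res b\Om$. At every point of $\Gamma\cap b\Om$ outside $\spt T_0$ the density of $T$ is $\frac Q2$, and the point is regular if $Q=1$. Moreover $T_0=0$, unless $b\Om$ contains a smooth minimal $m$-dimensional submanifold of $M$.
\end{Thm}

\begin{proof}
Let $V$ be the varifold of $T$. Outside $\spt T_0$ we have $V=V_+$. Two vectors which point strictly into $\Om$ are not opposite, so Theorem~\ref{t1.1} and Proposition~\ref{p1.2} give the first assertion.

Let $V_0=V-V_+$ be the varifold of $T_0$. It minimizes to first order off $\Gamma$, because $V_+$ is stationary there, and almost all its planes are tangent to $b\Om$. Take fields supported off $\Gamma$. If $X$ is tangent to $b\Om$, then both $\pm X$ are admissible and $\delta V_0(X)=0$. If $X$ is a nonnegative multiple of the inner normal, then $\delta V_0(X)\le0$ by \eqref{1.2}, and again $\delta V_0(X)=0$. So $V_0$ is stationary in $M\setminus\Gamma$. If $V_0\ne0$, a dense open part of its support is a smooth minimal submanifold, by \cite[\S8]{A72}.
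\end{proof}

When the barrier is a hyperplane, $T_0$ is a minimizer in a space of lower dimension and the argument can be repeated. This leads to a criterion which involves $\Gamma$ alone.

\begin{Thm}
\label{t1.4}
Let $T$ be minimizing in $\R^n$ and let $x_o\in\Gamma$. Assume that there is no union $\Gamma'$ of connected components of $\Gamma$ such that $x_o$ is in the relative interior of $\conv\Gamma'$. Then $T$ has density $\frac Q2$ at $x_o$, and $x_o$ is regular if $Q=1$.
\end{Thm}

\begin{proof}
We construct minimizing integral currents $T=S_0,S_1,\dots$ such that $\Gamma_k:=\spt\partial S_k$ is a union of components of $\Gamma$. Suppose that $S_{k-1}$ is given. If $x_o\notin\spt S_{k-1}$ we stop. Otherwise, by the convex hull property \cite[19.2]{S83},
$$
x_o\in\spt S_{k-1}\subset K:=\conv\Gamma_{k-1}.
$$
By hypothesis $x_o$ is on the relative boundary of $K$. So there is an affine function $u_k$ with $u_k(x_o)=0$ which is nonnegative, and not identically zero, on $K$. We set
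$$
S_k=S_{k-1}\res\{u_k=0\},\qquad W_k=S_{k-1}-S_k,
$$
and apply Theorem~\ref{t1.1} to the varifold of $S_{k-1}$, the half-space $\{u_k>0\}$ and the boundary $\Gamma_{k-1}$. By (i), the supports of $S_k$ and $W_k$ are disjoint outside $\Gamma_{k-1}$. Hence $\partial S_k$ is a flat $(m-1)$-cycle supported in $\Gamma_{k-1}$, and by the constancy theorem \cite[4.1.31]{F69} it is a combination of components of $\Gamma_{k-1}$. Thus $S_k$ is integral, and it is minimizing because $\|S_{k-1}\|=\|S_k\|+\|W_k\|$. Since $\Gamma_k\subset K\cap\{u_k=0\}$, the dimension of the convex hull drops at each step. Also, $S_k=0$ if $\Gamma_k$ is empty. The construction therefore ends at some $k=r$, and near $x_o$ the varifold of $T$ is the sum of those of $W_1,\dots,W_r$.

If $x_o\notin\Gamma_{k-1}$, then $x_o\notin\spt W_k$ by (i). If $x_o\in\Gamma_{k-1}$, then by (iii) each tangent varifold of $W_k$ is supported in $\Sigma$ and finitely many half-planes $H_\om$. Since $u_1,\dots,u_{k-1}$ vanish on $\spt W_k$, their directions satisfy
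\begin{equation}
\label{1.5}
du_1(\om)=\dots=du_{k-1}(\om)=0,\qquad du_k(\om)>0.
\end{equation}
Two vectors which satisfy \eqref{1.5}, for the same or for different values of $k$, cannot be opposite. We blow up all the $W_k$ along a common sequence and conclude by Proposition~\ref{p1.2}.
\end{proof}

\begin{Cor}
\label{c1.5}
Let $M=\R^n$ and $Q=1$.
\begin{itemize}
\item[(i)] If $T$ is minimizing in $\R^n$, every extreme point of $\conv\Gamma$ is regular. If $\Gamma$ is connected, so is every point of $\Gamma$ on the relative boundary of $\conv\Gamma$.
\item[(ii)] Let $m=2$, let $\Om$ be bounded with real analytic $2$-convex boundary, and let $\Gamma\subset b\Om$. If $T$ is minimizing in $\bar\Om$, every point of $\Gamma$ is regular.
\item[(iii)] Let $m=2$. In the situation of {\rm(ii)}, or if $T$ is minimizing in $\R^n$ and $\Gamma$ is a Jordan curve on the relative boundary of $\conv\Gamma$, the support of $T$ is a compact branched minimal surface of finite genus.
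\end{itemize}
\end{Cor}

\begin{proof}
Part (i) is contained in Theorem~\ref{t1.4}. For (ii), by Theorem~\ref{t1.3} it suffices to show that $b\Om$ contains no piece of a minimal surface. In isothermal coordinates such a piece is the real part of a nonconstant holomorphic map $h=(h_1,\dots,h_n)$. Then $(e^{h_1},\dots,e^{h_n})$ is a nonconstant holomorphic curve in
$$
\{w\in(\C\setminus\{0\})^n:\ (\log|w_1|,\dots,\log|w_n|)\in b\Om\}.
$$
This is impossible: by Diederich--Forn{\ae}ss \cite{DF78}, a compact real analytic subvariety of $\C^n$ contains no germ of a complex curve.

In both cases of (iii), $T$ is regular along $\Gamma$ and is locally minimizing in $\R^n\setminus\Gamma$; in the situation of (ii) we use here that $\spt T\setminus\Gamma\subset\Om$, by Theorem~\ref{t1.1}(i). By \cite{C88,DSS}, the interior singular points of such a current are isolated, and near each of them the support is a finite union of branched minimal discs. They cannot accumulate at $\Gamma$, so there are finitely many.
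\end{proof}

\begin{Exa}
Let $D\subset\R^m$ be a bounded smooth convex domain and let $\Gamma$ be the graph of an arbitrary smooth map $f:bD\to\R^{n-m}$. Each point of $\Gamma$ has a vertical supporting hyperplane which does not contain $\Gamma$. By Corollary~\ref{c1.5}, every minimizer with boundary $\cur\Gamma$ is smooth near $\Gamma$. If $D=\{\sum x_i^4<1\}$ and $f$ vanishes to third order at $(1,0,\dots,0)$, the second fundamental form of $\Gamma$ is zero at the corresponding point, so $\Gamma$ lies on no uniformly convex hypersurface.

To test the hypotheses, take in $\C^2$ the discs
$$
D_1=\{z_2=0,\ |z_1|\le1\},\qquad D_2=\{z_1=0,\ |z_2-1|\le1\}.
$$
The current $T=\cur{D_1}+\cur{D_2}$ is calibrated by the K\"ahler form, hence minimizing, and its boundary consists of two disjoint circles. The origin is a boundary point of density $\frac32$, and is not regular. Therefore:
\begin{itemize}
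\item The exceptions in Theorems~\ref{t1.3} and~\ref{t1.4} cannot be omitted. Indeed $T$ lies in the half-space $\operatorname{Re}z_2\ge0$, whose boundary passes through the origin.
\item Condition \eqref{1.2} is needed in a whole neighborhood of the point. For $\Om=\{\operatorname{Re}z_2>-e^{-1/|z_1|^2}\}$, the support of $T$ meets $b\Om$ only at the origin, where the curvature of $b\Om$ vanishes to infinite order.
\end{itemize}
\end{Exa}

\section{Proof of Theorem~\ref{t1.1}}
\label{s2}

All the assertions are local, and there is nothing to prove away from $b\Om$. We work in a small ball around a point $x_o\in b\Om$, which we take as the origin. We identify a plane $P$ with the orthogonal projection onto it, write $D$ for the Euclidean derivative, and put $\nabla^Pf=P(Df)$. The symbols $\nabla$ and $\Hess$ without superscript refer to $M$.

We begin by choosing a defining function, in the same way as for Euclidean $m$-convex domains (cf. \cite{Fo22}). Let $d$ be the distance from $b\Om$ in $M$. The form $\Hess d$ has $\nabla d$ in its kernel, and on $(\nabla d)^\perp$ it is minus the second fundamental form of the level set of $d$. The sum of the $m$ smallest principal curvatures of this level set is a Lipschitz function of the point, and is nonnegative on $b\Om$. Any $m$-plane $P\subset T_xM$ has a basis $e_1,\dots,e_{m-1},\ \cos\vartheta\,e_m+\sin\vartheta\,\nabla d$, where $e_1,\dots,e_m$ are orthonormal and orthogonal to $\nabla d$. Hence, for a constant $K>0$,
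$$
\tr_P\Hess d=\sum_{i=1}^m\Hess d(e_i,e_i)-\sin^2\vartheta\,\Hess d(e_m,e_m)\le Kd+K|\nabla^Pd|^2
$$
on $\bar\Om$. The function $v=1-e^{-Kd}$ is then comparable to $d$ and satisfies
\begin{equation}
\label{2.1}
\tr_P\Hess v\le K^2de^{-Kd}\le Kv\quad\text{for all $x\in\bar\Om$ and $P\subset T_xM$.}
\end{equation}
We extend $v$ smoothly to a ball of $\R^n$.

\medskip
We show that $V_+$ is stationary, using the logarithmic estimate for positive supersolutions. Let $\varphi$ be a test function supported off $\Gamma$ and let $\eps>0$. The field $\varphi^2\nabla v/(v+\eps)$ does not point out of $\Om$, so by \eqref{2.1}
$$
0\le\int\Big(\frac{2\varphi\,\nabla^P\varphi\cdot\nabla^Pv}{v+\eps}-\frac{\varphi^2|\nabla^Pv|^2}{(v+\eps)^2}+K\varphi^2\Big)dV.
$$
The Cauchy--Schwarz inequality gives
\begin{equation}
\label{2.2}
\int\frac{\varphi^2|\nabla^Pv|^2}{(v+\eps)^2}\,dV\le\int\big(4|\nabla^P\varphi|^2+2K\varphi^2\big)dV.
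\end{equation}
Letting $\eps\to0$, we see that off $\Gamma$ we have $\nabla^Pv=0$ almost everywhere on $\{v=0\}$, and that $|\nabla^Pv|/v$ is locally square integrable for $V_+$.

Now let $X$ be any field tangent to $M$ and supported off $\Gamma$. The fields $\pm\frac v{v+\eps}X$ vanish on $b\Om$, so both are admissible, and
$$
0=\int\Big(\frac v{v+\eps}\Div_PX+\frac{\eps v}{(v+\eps)^2}\,\frac{\nabla^Pv}{v}\cdot X\Big)dV_+.
$$
The factor $\eps v/(v+\eps)^2$ is bounded by $1$ and tends to $0$. By dominated convergence, $\delta V_+(X)=0$.

It follows that $V_+$ satisfies \eqref{1.3}, with $H$ equal to the trace on $P$ of the second fundamental form of $M$. Say $|H|\le\Lambda$. For a smooth function $f$ we put
$$
Lf=\tr_PD^2f+H\cdot Df=\tr_P\Hess(f|_M),
$$
so that $Lv\le Kv$ on $\bar\Om$. Taking $X=\varphi Df$ in \eqref{1.3}, we obtain
\begin{equation}
\label{2.3}
\int\nabla^P\varphi\cdot\nabla^Pf\,dV_+=-\int\varphi\,Lf\,dV_+\qquad\text{for $\varphi$ supported off $\Gamma$.}
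\end{equation}

\medskip
We complete the proof of (i). Suppose that $0\in\spt\|V_+\|\setminus\Gamma$. Since $V_+$ is integral with bounded mean curvature near $0$, we have $\Theta(V_+,0)\ge1$ (see \cite[\S17]{S83}). The function $g=\eps/(v+\eps)$ satisfies, on $\bar\Om$,
\begin{equation}
\label{2.4}
g(0)=1,\qquad 0<g\le1,\qquad Lg\ge-\frac{\eps\,Lv}{(v+\eps)^2}\ge-Kg.
\end{equation}
We apply to $g$ the mean value inequality of Michael--Simon \cite{MS73}. We recall its proof to make sure that the constant does not depend on $\eps$. Let $\gamma$ be smooth and nonincreasing, with $\gamma=1$ on $[0,\frac12]$ and $\gamma=0$ on $[1,\infty)$. For small $s$ and $r=|x|$, set
$$
I(s)=\int g\,\gamma(r/s)\,d\|V_+\|,\qquad\psi(x)=\int_r^\infty\gamma(t/s)\,t\,dt.
$$
Then $D\psi=-\gamma(r/s)x$ and $0\le\psi\le\frac12s^2\gamma(r/s)$. By \eqref{2.3} and \eqref{2.4},
$$
\int\gamma(r/s)\,x\cdot\nabla^Pg\,dV_+=\int\psi\,Lg\,dV_+\ge-\tfrac12Ks^2I(s).
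$$
We insert $X=g\,\gamma(r/s)\,x$ in \eqref{1.3}. Since $\gamma'\le0$ and $|\nabla^Pr|\le1$, we get
$$
mI(s)-sI'(s)-\tfrac12Ks^2I(s)\le\Lambda sI(s).
$$
So $e^{\Lambda s+Ks^2/4}s^{-m}I(s)$ is nondecreasing. Comparing its limit at $0$ with its value at a fixed small $s$, we find
$$
1\le\Theta(V_+,0)\,g(0)\le C\int_{B_s}\frac\eps{v+\eps}\,d\|V_+\|,
$$
with $C$ independent of $\eps$. But $v>0$ almost everywhere for $\|V_+\|$, so the right side tends to $0$ with $\eps$. This contradiction proves (i).

\medskip
We turn to (ii), and assume from now on that $0\in\Gamma$. The barrier is built from the Euclidean distance $\rho$ to $\Gamma$. This works in every codimension because $\Gamma$ has dimension $m-1$, so that no $m$-plane can be tangent to it.

Near $0$ the function $\rho^2$ is smooth, and $D^2(\rho^2/2)=\pi+O(\rho)$, where $\pi$ is the projection onto the normal space of $\Gamma$ at the nearest point. For every $m$-plane we have $\tr_P\pi\ge m-(m-1)=1$. Also $D\rho$ is a unit vector in the range of $\pi$, whence
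$$
D^2\rho=\frac{\pi-D\rho\otimes D\rho}\rho+O(1),\qquad\pi-D\rho\otimes D\rho\ge0.
$$
So we can choose $C$ and $0<R<\frac12$, with $KR^2<1$, such that on $B_{2R}\setminus\Gamma$
$$
L\rho\ge-C,\qquad L\rho^2\ge1,\qquad L|x-y|^2\le C\quad\text{for $y\in\Gamma\cap B_R$.}
$$
We put $A=2C+1$, choose $\eta>0$ with $\eta+A\eta^2\le R^2$, and define
$$
b_y=\rho+A\rho^2-|x-y|^2,\qquad U_y=\{|x-y|<R,\ 0<\rho<\eta\}.
$$
Then
\begin{equation}
\label{2.5}
Lb_y\ge1\ \text{ on $U_y$},\qquad b_y\le R^2\ \text{ on $\bar U_y$},
\end{equation}
and $b_y\le0$ at the points of $\bar U_y$ where $\rho=0$ or $|x-y|=R$.

The compact set $\spt\|V_+\|\cap\bar B_{2R}\cap\{\rho=\eta\}$ does not meet $\Gamma$. By (i) it does not meet $b\Om$ either, so $v\ge cR^2$ on it for some $c>0$. Hence $w:=cb_y-v$ is nonpositive on $\spt\|V_+\|\cap bU_y$. At the points of $\spt\|V_+\|\cap U_y$ where $w>0$ we have $v<cR^2$, and \eqref{2.5} gives
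\begin{equation}
\label{2.6}
Lw\ge c-Kv\ge c(1-KR^2)>0.
\end{equation}
Let $\tau>0$, and let $f$ be smooth and nondecreasing, zero on $(-\infty,\tau]$ and positive on $(\tau,\infty)$. The set $\spt\|V_+\|\cap\bar U_y\cap\{w\ge\tau\}$ is a compact subset of $U_y$. We multiply $f(w)$ by a cutoff which is supported in $U_y$ and equals $1$ near this set, and use the product as test function in \eqref{2.3}. This gives
$$
0\le\int_{U_y}f'(w)|\nabla^Pw|^2dV_+=-\int_{U_y}f(w)\,Lw\,dV_+.
$$
In view of \eqref{2.6}, $w\le\tau$ on $\spt\|V_+\|\cap U_y$. Since $\tau$ is arbitrary, $v\ge cb_y$ there.

Finally, given $x\in\spt\|V_+\|\setminus\Gamma$ with $|x|<\eta$, we take for $y$ the point of $\Gamma$ nearest to $x$. Then $|y|<2\eta<R$, $x\in U_y$ and $b_y(x)\ge\rho(x)$. Therefore
\begin{equation}
\label{2.7}
v\ge c\rho\quad\text{on $\spt\|V_+\|\cap B_\eta$,}
\end{equation}
which is (ii).

\medskip
It remains to prove (iii). Let $W$ be the restriction to $\R^n\setminus\Sigma$ of a tangent varifold of $V_+$ at $0$. We now write $\rho$ for the distance from $\Sigma$, and we put $\nu=D\rho$ and $\ell=dv(0)$. The varifold $W$ is stationary in $\R^n\setminus\Sigma$, and it is integral by the compactness theorem \cite[\S6]{A72}. By (A), it has finite mass on bounded sets and $x\in P$ for $W$-almost every $(x,P)$. By \eqref{2.7}, its support lies in $T_0M\cap\{\ell\ge c\rho\}$. Since $v|_\Gamma$ has a minimum at $0$, the linear function $\ell$ vanishes on $\Sigma$, and so $|\ell|\le C\rho$.

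A cone in a wedge is a union of half-planes, as in \cite[\S5]{A75}; here is a direct argument. If $w_1,\dots,w_{m-1}$ is an orthonormal basis of $\Sigma$, then
\begin{equation}
\label{2.8}
\rho\,\tr_PD^2\rho=m-\sum_i|Pw_i|^2-|P\nu|^2=\sum_i|P^\perp w_i|^2+|P^\perp\nu|^2=:E.
\end{equation}
Take $\zeta=\gamma(|x|/s)\,\big(1-\gamma(\rho/\eps)\big)$ with $s>0$ arbitrary. Formula \eqref{2.3} holds for $W$ with $H=0$. We use it first with $\varphi=\zeta\ell$, $f=\rho$, and then with $\varphi=\zeta\rho$, $f=\ell$. Subtraction yields
\begin{equation}
\label{2.9}
\int\zeta\,\frac\ell\rho\,E\,dW=-\int\nabla^P\zeta\cdot\big(\ell\,\nabla^P\rho-\rho\,\nabla^P\ell\big)\,dW.
\end{equation}
The derivative of $\gamma(|x|/s)$ contributes nothing to the right side, because $x\in P$ and $x\cdot(\ell D\rho-\rho D\ell)=0$. The derivative of the second factor contributes at most $C\|W\|(B_s\cap\{0<\rho\le\eps\})$, which tends to $0$ with $\eps$. Since $\ell/\rho\ge c$ and $E\ge0$, we conclude that $E=0$ almost everywhere. By \eqref{2.8}, this means that $P=\Sigma\oplus\R\nu$ almost everywhere.

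We write points as $x=z+\rho\nu$, with $z\in\Sigma$, $\rho>0$ and $\nu$ in the unit sphere of $\Sigma^\perp$. For the planes just found,
$$
\Div_P(\varphi w_i)=\partial_{w_i}\varphi,\qquad\Div_P(\varphi\nu)=\partial_\rho\varphi.
$$
Since $W$ is stationary, $\|W\|=dz\,d\rho\otimes\sigma$ for a finite measure $\sigma$ on the sphere. The density of this measure at $z+\rho\om$ is $\sigma(\{\om\})$, and it is a positive integer almost everywhere. Hence $\sigma$ is a finite sum of unit point masses, and $W$ is the sum of the corresponding half-planes $H_\om$. Each of their directions belongs to $T_0M$ and satisfies $\ell(\om)\ge c$, so it points strictly into $\Om$.
\qed

\end{document}
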